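\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=2cm, headsep=0.7cm, footskip=1cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{example}{Example}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\HLM}[1]{\mathcal{H}_L^{\smash{#1}}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
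\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\setenumerate{label=(\alph*)}

\title[Hamiltonian isotopies preserve orientation but not homology]{Hamiltonian isotopies of relatively exact Lagrangians \\ preserve orientation but not homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a closed, connected, relatively exact Lagrangian of dimension $n$. J.~Smith proved that Hamiltonian diffeomorphisms preserving $L$ act trivially on $\rH_n(L;\ZZ)$. We determine all degrees in which such a statement holds: the action on $\rH_j(L;\ZZ)$ is trivial for $j\in\{0,1,n-1,n\}$, whether or not $L$ is orientable, and can be non-trivial whenever $2\leq j\leq n-2$. In every dimension $n\geq 4$, this disproves the conjecture that relatively exact Lagrangians have trivial Hamiltonian monodromy. For $n\geq 5$ we realise the whole level-$2$ congruence subgroup of $\GL_k(\ZZ)$ as a homological monodromy group.
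\end{abstract}

\maketitle

Let $(X,\omega)$ be a symplectic manifold which is closed or \emph{Liouville}, the latter meaning that it is the completion of a compact Liouville domain. Let $L\subset X$ be a closed, connected Lagrangian of dimension $n$ which is \emph{relatively exact}, so every disc with boundary on $L$ has area zero. We allow $L$ to be non-orientable. Write $\Ham(X,L)$ for the group of Hamiltonian diffeomorphisms $\phi$ with $\phi(L)=L$, and $\HLM{\ZZ}$ for its image in the automorphism group of $\rH_*(L;\ZZ)$.

Smith \cite{Smith} showed that if $L$ is orientable then $\Ham(X,L)$ preserves its orientation, with no spin hypothesis. In this note we find out how much of the rest of the integral homology is preserved. We begin with the positive result.

\begin{theorem}\label{thmA}
Let $\phi\in\Ham(X,L)$.
\begin{enumerate}
\item The map $\phi|_L$ has an orientation-preserving lift to the universal cover of $L$ which commutes with a subgroup of finite odd index in the deck group. Moreover, $\phi$ acts trivially on $\rH_j(L;\ZZ)$ for $j\in\{0,1,n-1,n\}$.
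\item If $w_2(L)$ vanishes on the kernel of $\pi_2(L)\to\pi_2(X)$ then $\phi$ acts trivially on all of $\rH_*(L;\ZZ)$.
\end{enumerate}
\end{theorem}

\begin{example}
If the universal cover of $L$ is spin, for instance if $L$ is homotopy equivalent to a product of real projective spaces, then $\HLM{\ZZ}$ is trivial.
\end{example}

Our main result is that the hypothesis in (b) cannot be dropped. Let $P_n$ be the non-trivial linear $S^{n-2}$-bundle over $S^2$, so that $P_4=\CC\PP^2\#\overline{\CC\PP}{}^2$.

\begin{theorem}\label{thmB}
For each $n\geq4$ there are a Liouville manifold $Y$, an exact Lagrangian $P_n\subset Y$, and an element of $\Ham(Y,P_n)$ which acts as $-1$ on $\rH_2(P_n;\ZZ)$ and $\rH_{n-2}(P_n;\ZZ)$.
\end{theorem}

\begin{example}
For $n=5$ one can take $Y$ to be the variety of complex symmetric $3\times3$ matrices $\Sigma$ with
\[
\det\Sigma-\tr\Sigma=C,
\]
where $C$ is a large positive constant, with a K\"ahler form invariant under conjugation by $\SO(3)$. The Hamiltonian diffeomorphism is conjugation by $\diag(1,-1,-1)$.
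\end{example}

For $n\geq5$ these examples can be implanted in other manifolds, several at a time. By an \emph{odd pair} in an $n$-manifold we mean an embedded $2$-sphere $A$ with non-trivial normal bundle and an embedded $(n-2)$-sphere $F$ with trivial normal bundle, meeting transversely in one point. We orient $A$ and co-orient $F$ so that $A\cdot F=1$.

\begin{theorem}\label{thmC}
Let $L$ be any closed, connected manifold of dimension $n\geq5$, and let $(A_i,F_i)$ be finitely many odd pairs in $L$, which may meet one another. Then $L$ embeds as an exact Lagrangian in a Liouville manifold $X$ in such a way that each of the reflections
\[
\alpha\mapsto\alpha-2(\alpha\cdot F_i)[A_i]
\]
of $\rH_2(L;\ZZ)$ is induced by an element of $\Ham(X,L)$.
\end{theorem}

Together, the three theorems give the following sharp statements.

\begin{corollary}\leavevmode
\begin{enumerate}
\item Let $0\leq j\leq n$. The action of $\Ham(X,L)$ on $\rH_j(L;\ZZ)$ is trivial for all pairs $(X,L)$ as above with $\dim L=n$ if and only if $j\in\{0,1,n-1,n\}$.
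\item For $n\geq5$ and $k\geq1$, the connected sum $L$ of $k$ copies of $P_n$ has an exact Lagrangian embedding in a Liouville manifold for which the action on $\rH_2(L;\ZZ)$ gives an isomorphism
\[
\HLM{\ZZ}\cong\ker\big(\GL_k(\ZZ)\to\GL_k(\ZZ/2)\big).
\]
For every relatively exact embedding of $L$, the group $\HLM{\ZZ}$ is contained in this one.
\item Let $Q$ be a closed, connected manifold of dimension $n\geq5$. Then $L=Q\#(S^2\times S^{n-2})$ has a relatively exact embedding with $\HLM{\ZZ}$ non-trivial if and only if the universal cover of $Q$ is not spin.
\end{enumerate}
\end{corollary}

\begin{remark}
The action in Theorem \ref{thmB} is already non-trivial over $\mathbb{Q}$, and over $\ZZ/m$ for every $m\geq3$. By part (b) of the corollary, the monodromy group of a simply connected exact Lagrangian can contain non-abelian free groups. We do not know whether a relatively exact \emph{spin} Lagrangian can have monodromy which is not homotopic to the identity.
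\end{remark}

The study of $\HLM{\ZZ}$ began with M.-L.~Yau's work \cite{Yau} on monotone tori. For relatively exact $L$, Hu--Lalonde--Leclercq \cite{HLL} proved that $\Ham(X,L)$ acts trivially on $\rH_*(L;\ZZ/2)$, and that elements preserving a relative spin structure act trivially on $\rH_*(L;\ZZ)$. Porcelli \cite{Porcelli} obtained the integral statement when $w_2(L)$ vanishes on every torus in $L$ that extends to a solid torus in $X$. He also showed, with no hypothesis on $w_2$, that $\Ham(X,L)$ fixes each conjugacy class in $\pi_1(L)$. These results and Smith's are collected in \cite[Theorem 1.3]{PorcelliC0}, where they motivate the conjecture that $\phi|_L$ is always isotopic to the identity \cite[Conjecture 1.4]{PorcelliC0}. Further evidence came from Courte--Porcelli \cite{CP} for the zero section of $T^*T^n$, and from Porcelli and I.~Smith \cite{PS} for homotopy spheres. Theorem \ref{thmB} disproves the conjecture. To our knowledge it gives the first relatively exact examples in which $\phi|_L$ is not homotopic to the identity.

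In Theorem \ref{thmA}(a), degree $1$ follows from Porcelli's result on conjugacy classes and degree $n$ is Smith's theorem. For orientable $L$, degree $n-1$ follows from these by duality. What is new there is the statement about lifts, and degree $n-1$ for non-orientable $L$. Part (b) is a modest refinement of Porcelli's criterion. Our proof of Theorem \ref{thmA} uses his neck-stretching argument, which builds on \cite{Hofer}, together with a dimension count that plays the part of Smith's grading argument. Theorems \ref{thmB} and \ref{thmC} need no holomorphic curves. The idea is to deform a complexification of $P_n$ to an affine variety with more symmetry. The gluing in Theorem \ref{thmC} is a version of Lazarev's stacking of Weinstein cobordisms \cite{Lazarev}.

\begin{proof}[Proof of Theorem \ref{thmA}]
After a cutoff we may assume that $\phi=\phi_1$ for a compactly supported Hamiltonian isotopy $\phi_t$ starting at the identity. Fix a compatible almost complex structure $J$, cylindrical at infinity. Given a smooth function $\beta:\RR\to[0,1]$ which equals $0$ or $1$ near each end, consider finite-energy maps $u:\RR\times[0,1]\to X$ satisfying
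\[
\bar\partial_Ju=\nu(u),\qquad u(s,0)\in L,\qquad\phi_{\beta(s)}(u(s,1))\in L.
\]
Here $\nu$ is a compactly supported Hamiltonian perturbation term, vanishing near the boundary of the strip. By removal of singularities, $u$ extends over $s=\pm\infty$ to a disc with moving Lagrangian boundary condition. The expected dimension of the moduli space at $u$ is $n+\mu(u)$, where $\mu$ is the Maslov index.

Choose a non-increasing $\beta_+$ which is $1$ for $s\leq0$ and $0$ for $s\geq1$, and put $\beta_-(s)=\beta_+(-s)$. For generic $\nu_\pm$ supported in $0<\pm s<1$, the corresponding moduli spaces $\cM_\pm$ are manifolds. By Sard's theorem we can fix a point $q\in L$ such that every $u\in\cM_\pm$ with $u(\mp\infty)=q$ has $\mu(u)\geq0$.

For $R\geq1$ let $\beta_R(s)=\beta_+(|s|-R)$, and let $\nu_R$ be the sum of the translates of $\nu_\pm$ by $\pm R$. Extend these data smoothly to $R\in[0,1]$, with support in $|s|\leq2$, so that they vanish for $R$ near $0$. Each solution $u$ gives a disc $\hat u(s,t)=\phi_{t\beta_R(s)}(u(s,t))$ with boundary on $L$. Let $\cM_R$ consist of those solutions for which $\hat u$ is null-homotopic in $(X,L)$, and put $\ev(u)=u(0,0)$. These solutions have Maslov index $0$, and by Stokes' theorem their energy is bounded independently of $R$. Relative exactness excludes sphere and disc bubbles, so the union of the $\cM_R$ over a compact interval is compact. The space $\cM_0=L$ consists of the constants, which are regular.

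Suppose $u_k\in\cM_{R_k}$ with $R_k\to\infty$. On the neck $|s|\leq R_k$ the map $u_k$ is $J$-holomorphic with both boundaries on $L$, so no bubble forms there either. By Gromov compactness, a subsequence converges to a pair $(u_-,u_+)\in\cM_-\times\cM_+$, with the middle of the neck collapsing to the point $u_-(+\infty)=u_+(-\infty)$, and $\mu(u_-)+\mu(u_+)=0$. This has two consequences for large $R$.

First, $u(0,1)$ is close to $u(0,0)$ for all $u\in\cM_R$. Follow the boundary of $\hat u$ from $(0,0)$ through $-\infty$ to $(0,1)$, and then follow the image under $\phi$ of the short geodesic in $L$ from $u(0,1)$ to $u(0,0)$. This gives a path $\gamma_u$ in $L$ from $\ev(u)$ to $\phi(\ev(u))$, depending continuously on $u$. Thus
\begin{equation}\label{eqHomotopy}
\phi\circ\ev\simeq\ev.
\end{equation}
Call $u$ \emph{even} if transport of local orientations along $\gamma_u$ agrees with $\rmd\phi$. This condition is locally constant in $u$.

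Second, every $u\in\cM_R$ with $\ev(u)=q$ is even. Indeed, a limit of such solutions has $\mu(u_\pm)\geq0$ by the choice of $q$, and hence $\mu(u_-)=0$. The Lagrangian subbundle along the boundary of $u_-$ is therefore orientable. This subbundle is the pullback of $TL$ along the limit of the paths $\gamma_u$, with its ends glued by $\rmd\phi$, so its orientability is exactly the required condition.

Fix a large $R$. By compactness, both properties survive a small perturbation of the terms $\nu_r$ for $0<r\leq R$. After a generic such perturbation, $W=\bigsqcup_{0\leq r\leq R}\cM_r$ is a compact cobordism from $L$ to a closed $n$-manifold $M=\cM_R$, and $\ev:W\to L$ restricts to the identity on $L$.

(a) Some component $M'$ of $M$ maps to $L$ with non-zero mod-$2$ degree. Then $\Gamma=\ev_*\pi_1(M')$ has finite odd index in $\pi=\pi_1(L)$, since $\ev|_{M'}$ factors through the corresponding cover. Also $M'$ surjects onto $L$, so it contains a solution $u$ with $\ev(u)=q$, which we use as base point. The path $\gamma_u$ determines a lift $\tilde\phi$ of $\phi|_L$ to the universal cover. This lift commutes with $\Gamma$ by \eqref{eqHomotopy}, and preserves orientation because $u$ is even.

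Let $\cO$ be the orientation local system of $L$. For $i\leq1$ we have $\rH_{n-i}(L;\ZZ)\cong\rH^i(\pi;\cO)$, and $\phi$ acts on this group through conjugation by $\tilde\phi$ on $\pi$ and the identity on the coefficients. The action therefore does not change the restriction of a class to $\Gamma$. By transfer, the kernel of restriction consists of odd torsion, and $\rH_n(L;\ZZ)$ and $\rH_{n-1}(L;\ZZ)$ have none. This settles degrees $n$ and $n-1$. Degree $0$ is clear, and degree $1$ holds because $\phi$ fixes all conjugacy classes in $\pi$ \cite[Theorem 1.3(4)]{PorcelliC0}.

(b) Consider a loop of Cauchy--Riemann operators on the disc, of Maslov index $0$, with boundary conditions forming a bundle $\Lambda\to S^1\times\partial D^2$. The first Stiefel--Whitney class of the determinant line evaluates on this loop as
\[
\langle w_2(\Lambda),[S^1\times\partial D^2]\rangle+\langle w_1(\Lambda),[S^1\times\mathrm{pt}]\rangle;
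\]
see \cite[Lemma 11.7]{Seidel} or \cite[Theorem 1.1]{Georgieva}. For a loop in $W$, the bundle $\Lambda$ is the pullback of $TL$ to the torus swept out by the boundaries of the discs $\hat u$. These discs are null-homotopic, so we can homotope the loop of discs until it passes through a constant disc. The torus is thus homologous in $L$ to a sphere which bounds a ball in $X$, and the first term vanishes by hypothesis. Hence $w_1(W)=\ev^*w_1(L)$.

The cobordism now provides a class $[M]\in\rH_n(M;\ev^*\cO)$ with $\ev_*[M]=[L]$. For $\alpha\in\rH^*(L;\cO)$ we have $\ev_*(\ev^*\alpha\cap[M])=\alpha\cap[L]$. By Poincar\'e duality, $\ev_*:\rH_*(M;\ZZ)\to\rH_*(L;\ZZ)$ is surjective, and \eqref{eqHomotopy} completes the proof.
\end{proof}

We now turn to the examples, starting with an algebraic model of $P_n$. Take coordinates
\[
S=\begin{pmatrix}a&b\\b&c\end{pmatrix},\qquad\xi=\begin{pmatrix}\xi_1\\\xi_2\end{pmatrix},\qquad z,\qquad x,\qquad y
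\]
on $\CC^{n+2}$. If $n\geq5$ then $z\in\CC^{n-5}$ and $x,y\in\CC$. If $n=4$ then $z\in\CC$, and $x$ and $y$ are absent and should be read as $0$. Define
\begin{gather*}
P_\CC=\{\det S=1,\ \xi^TS\xi+z^Tz+1=xy\},\\
\rho_0=\|S\|^2+|\xi|^2+|S\xi|^2+2|z|^2+|x|^2+|y|^2,
\end{gather*}
where $\|S\|^2=|a|^2+2|b|^2+|c|^2$. The variety $P_\CC$ is smooth, and $\rho_0$ is proper and strictly plurisubharmonic on $\CC^{n+2}$. Both are preserved by complex conjugation $\sigma$, and by the linear involution $g$ which negates $b$ and $\xi_2$.

On $P_\CC$ we have
\[
\rho_0=4+|a-\bar c|^2+|b+\bar b|^2+|S\xi+\bar\xi|^2+|z+\bar z|^2+|x-\bar y|^2.
\]
So $\rho_0-4$ is comparable to the squared distance between a point and its image under the antiholomorphic involution
\[
(S,\xi,z,x,y)\mapsto(\bar S^{-1},-\bar S\bar\xi,-\bar z,\bar y,\bar x)
\]
of $P_\CC$. It follows that $\rho_0|_{P_\CC}$ has a Morse--Bott minimum along the fixed locus $P$ of this involution.

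On $P$ the matrix $S$ ranges over the $2$-sphere $\{c=\bar a,\ b\in i\RR,\ |a|^2+|b|^2=1\}$. Over this sphere the equation $S\xi=-\bar\xi$ defines a real plane bundle $E$. The section $\xi=(1-\bar a,-\bar b)^T$ of $E$ has a single, transverse zero, so $w_2(E)\neq0$. The remaining equation of $P$ is $|\xi|^2+|z|^2+|x|^2=1$, with $z$ imaginary. Thus $P$ is the sphere bundle of $E\oplus\RR^{n-3}$, which is $P_n$. The involution $g$ acts by a reflection on the section given by a constant unit vector in $\RR^{n-3}$, and by a reflection on the fibre over $S=I$. Hence \emph{$g$ acts as $-1$ on $\rH_2(P;\ZZ)$ and $\rH_{n-2}(P;\ZZ)$}.

For a strictly plurisubharmonic function $\rho$ we write $\lambda_\rho=-\rmd^c\rho$. Then $\rmd\lambda_\rho$ is a K\"ahler form, the Liouville field of $\lambda_\rho$ is the gradient of $\rho$, and $\lambda_\rho$ vanishes at the critical points of $\rho$. See \cite{CE} for these facts, and for the regularised maximum used below. The next two lemmas let us find $P$ as a Lagrangian in small deformations of $P_\CC$.

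\begin{lemma}\label{lemDeform}
Let $\ell_1$ and $\ell_2$ be $g$-invariant linear functions on $\CC^{n+2}$, and let
\[
Y=\{\det S=1+\eps\ell_1,\ \xi^TS\xi+z^Tz+1+\eps\ell_2=xy\}.
\]
For small $\eps>0$ there are a $g$-equivariant embedding $f:P\to Y$ and a $g$-invariant strictly plurisubharmonic function $\rho$ on $\CC^{n+2}$, such that $\rho|_Y$ attains its minimum value $4$ exactly along $f(P)$ and is Morse--Bott there. The difference $\rho-\rho_0$ is supported in $\{\rho_0\leq6\}$ and tends to $0$ in $C^\infty$ as $\eps\to0$. The construction is smooth and uniform in compact families of $\ell_i$, and is $\sigma$-invariant if the $\ell_i$ have real coefficients.
\end{lemma}

\begin{proof}
Put $r=1+\eps\ell_1$ and $m=1+\eps\ell_2$. On a large ball containing $\{\rho_0\leq7\}$, define
\[
\Phi(S,\xi,z,x,y)=(r^{-1/2}S,\ r^{1/4}m^{-1/2}\xi,\ m^{-1/2}z,\ m^{-1/2}x,\ m^{-1/2}y),
\]
using principal branches. This holomorphic map commutes with $g$ and tends to the identity as $\eps\to0$, and within the ball $\Phi^{-1}(P_\CC)=Y$. Let $\chi$ be a function of $\rho_0$ which is $1$ where $\rho_0\leq5$ and $0$ where $\rho_0\geq6$. Then $f=\Phi^{-1}|_P$ and $\rho=\chi\cdot(\rho_0\circ\Phi)+(1-\chi)\rho_0$ have the stated properties.
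\end{proof}

\begin{lemma}\label{lemMoser}
Let $Y\subset\CC^N$ be a smooth affine variety, $\kappa$ the squared norm on $\CC^N$, and $\rho_\theta\geq0$ a compact smooth family of strictly plurisubharmonic functions on $Y$. There is a function $h$ with $h'>0$ and $h''\geq0$ such that, after modifying the $\rho_\theta$ outside any prescribed compact set, $(Y,\lambda_{\rho_\theta})$ and $(Y,\lambda_{h\circ\kappa})$ are Liouville manifolds and there is a smooth family of symplectomorphisms $\Psi_\theta$ from the former to the latter.

The modification and $\Psi_\theta$ depend on $\theta$ only through $\rho_\theta$, and respect every holomorphic or antiholomorphic symmetry shared by $\rho_\theta$ and $\kappa$. At each point, the differential of the modified function is a non-trivial, non-negative linear combination of $\rmd\rho_\theta$ and $\rmd\kappa$.
\end{lemma}

\begin{proof}
Choose $h$ so that $h\circ\kappa<-1$ near the prescribed set, and so that $h\circ\kappa>\rho_\theta+1$ for all $\theta$ outside a larger compact set. Replace $\rho_\theta$ by the regularised maximum of $\rho_\theta$ and $h\circ\kappa$.

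The Liouville field of $\lambda_\kappa$ is a constant multiple of the projection of the radial field to $TY$, so it is complete. That of $\lambda_{h\circ\kappa}$ is obtained from it by multiplying by a function with values in $(0,1]$. The real polynomial $\kappa$ has finitely many critical values on $Y$, so $(Y,\lambda_{h\circ\kappa})$ is a Liouville manifold. So is $(Y,\lambda_{\rho_\theta})$, which agrees with it near infinity. Moser's argument for the linear path from $\rho_\theta$ to $h\circ\kappa$ gives $\Psi_\theta$. Its vector field is compactly supported and involves no choices.
\end{proof}

Since $P$ is simply connected, all of its Lagrangian embeddings in Liouville manifolds are exact. We will also use the standard fact that an isotopy of exact Lagrangian embeddings of a closed manifold extends to an ambient Hamiltonian isotopy.

\begin{proof}[Proof of Theorem \ref{thmB} for $n\geq5$]
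Apply Lemma \ref{lemDeform} with $\ell_1=x$ and $\ell_2=\tr S$, so that
\begin{equation}\label{eqY}
Y=\{\det S=1+\eps x,\ \xi^TS\xi+z^Tz+1+\eps\tr S=xy\},
\end{equation}
and identify $P$ with $f(P)$. Use the first equation to eliminate $x$, and set
\[
\Sigma=\begin{pmatrix}a&b&\eps^{-1/2}\xi_2\\b&c&-\eps^{-1/2}\xi_1\\\eps^{-1/2}\xi_2&-\eps^{-1/2}\xi_1&\eps^{-2}y\end{pmatrix}.
\]
Then $\det\Sigma=\eps^{-2}y\det S-\eps^{-1}\xi^TS\xi$, and $Y$ becomes the hypersurface
\[
\eps(\det\Sigma-\tr\Sigma)=1+z^Tz.
\]
A singular point would have $z=0$ and $\adj\Sigma=I$, hence $\Sigma=\pm I$. So $Y$ is smooth for $\eps<1/2$.

The group $\SO(3)$ acts on $Y$ by conjugating $\Sigma$, and preserves $\kappa=\|\Sigma\|^2+|z|^2$. Let $R_\theta$ be the action of rotation through angle $\theta$ about the first axis. The key point is that $R_\pi$ negates $\Sigma_{12}$ and $\Sigma_{13}$ and fixes the other coordinates, so $R_\pi=g$.

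Apply Lemma \ref{lemMoser} to $\rho$ and $\kappa$. The flow $R_\theta$ preserves $\lambda_{h\circ\kappa}$, so it is Hamiltonian. Therefore $\phi_\theta=\Psi^{-1}R_\theta\Psi$ is a Hamiltonian flow on $(Y,\rmd\lambda_\rho)$. Since $\Psi$ commutes with $g$, we have $\phi_\pi=g$. Finally $\lambda_\rho$ vanishes along $P$, so $P$ is an exact Lagrangian, and $g$ acts on it as required.
\end{proof}

In dimension $4$ we replace the circle action by a loop of varieties. We trivialise this loop using shears and overshears, of the kind familiar from Anders\'en--Lempert theory \cite{AL}.

\begin{proof}[Proof of Theorem \ref{thmB} for $n=4$]
For $\tau\in\CC$, define
\[
G=\xi^TS\xi+z^2+1+\eps\xi_1,\qquad N_\tau=\{\det S=\tau+\eps z\}\subset\CC^6,\qquad Y_\tau=N_\tau\cap\{G=0\}.
\]
At a singular point of $Y_\tau$ we would have $2S\xi=-(\eps,0)^T$, and $\xi\xi^T$ would be a multiple of $\adj S$. Then $S\xi\xi^T$ would be a scalar $2\times2$ matrix of rank one, which is absurd. So each $Y_\tau$ is smooth. We claim that \emph{there are biholomorphisms $Y_0\to Y_\tau$ depending holomorphically on $\tau\in\CC$}.

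Assume this for the moment, and consider the linear maps
\[
g_\theta(a,b,c,\xi_1,\xi_2,z)=(a,e^{i\theta}b,e^{2i\theta}c,\xi_1,e^{-i\theta}\xi_2,z),
\]
which satisfy $g_\pi=g$. They preserve $G$ and multiply $\det S$ by $e^{2i\theta}$. Thus $g_\theta^{-1}(Y_{e^{2i\theta}})$ is the variety of Lemma \ref{lemDeform} with $\ell_1=e^{-2i\theta}z$ and $\ell_2=\xi_1$. Fix $\eps$ small enough for all $\theta$. Transport the function and embedding from that lemma to $Y_{e^{2i\theta}}$ using $g_\theta$, and then to $Y_0$ using the claim. We obtain strictly plurisubharmonic functions $\rho^\theta$ on $Y_0$, and embeddings $f_\theta:P\to Y_0$ onto their minima, with $\rho^\pi=\rho^0$ and $f_\pi=f_0\circ g$.

Apply Lemma \ref{lemMoser}, leaving the functions unchanged near all of the $f_\theta(P)$. Then $\Psi_\pi=\Psi_0$, and $\Psi_\theta\circ f_\theta$ is an isotopy of exact Lagrangian embeddings in $(Y_0,\lambda_{h\circ\kappa})$ from $\Psi_0\circ f_0$ to $\Psi_0\circ f_0\circ g$. Its Hamiltonian extension proves the theorem.

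To prove the claim, abbreviate $\tau+\eps z$ to $\delta$. Define a map $p_\tau$ from $N_\tau$ to $\CC^5$, with coordinates $(a,u,v,\zeta,z)$, by
\[
u=\xi_2,\qquad v=\eps b-\delta\xi_2,\qquad\zeta=a\xi_1+b\xi_2+\eps/2.
\]
The identity $a\,\xi^TS\xi=(a\xi_1+b\xi_2)^2+\xi_2^2\det S$ gives
\[
aG=G'\circ p_\tau,\qquad\text{where}\quad G'=\zeta^2-uv-\eps^2/4+a(z^2+1).
\]
On $\CC^5$ define functions $b'=(v+\delta u)/\eps$, $k_1=\zeta-\eps/2-b'u$ and $k_2=\delta+b'^2$. Then $(a,k_1,k_2,b',u)$ are global coordinates on $\CC^5$, since they determine $\delta$, $z$, $v$ and $\zeta$ in turn. Likewise $(a,\xi_1,c,b,\xi_2)$ are global coordinates on $N_\tau$. In these coordinates
\[
p_\tau(a,\xi_1,c,b,\xi_2)=(a,a\xi_1,ac,b,\xi_2).
\]
So $p_\tau$ is an isomorphism over $\{a\neq0\}$, and maps $\{a=0\}$ onto $C_\tau=\{a=k_1=k_2=0\}$. This surface lies in $\{a=G'=0\}$, and is obtained from $C_0$ by the translation $z\mapsto z-\tau/\eps$.

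Suppose that a holomorphic automorphism $T$ of $\CC^5$ preserves the functions $a$ and $G'$, and takes $C_0$ onto $C_\tau$. With $k_i$ defined using the parameter $\tau$, the functions $k_i\circ T\circ p_0$ on $N_0$ vanish along $\{a=0\}$, so they are divisible by $a$. Hence $T$ lifts uniquely to a holomorphic map $N_0\to N_\tau$. The same applies to $T^{-1}$, so the lift is a biholomorphism. It preserves $G$, and so takes $Y_0$ to $Y_\tau$. Holomorphic families of such $T$ have holomorphic families of lifts.

Call a function $\eta(u,v,\zeta)$ on the quadric $\{\zeta^2-uv=\eps^2/4\}$ \emph{attainable} if there is a holomorphic family $(T_s)_{s\in\CC}$ of automorphisms of $\CC^5$, preserving $a$ and $G'$, which act on $\{a=G'=0\}$ by $z\mapsto z+s\eta$. It remains to show that constants are attainable. Attainable functions form a vector space, by composition, and this space is invariant under the orthogonal group of the form $\zeta^2-uv$.

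The vector fields $\Theta=u\partial_z+2az\partial_v$ and $\Theta'=v\partial_z+2az\partial_u$ annihilate $a$ and $G'$. By direct integration, the fields $\Theta'$, $z\Theta$, and $e(u,\zeta)\Theta$ for entire $e$ are all complete. The first and last show that $v$ and $u\,e(u,\zeta)$ are attainable. The time-one flow of $z\Theta$ acts on $\{a=0\}$ by $z\mapsto\exp(u)z$, and conjugating by it shows that $\exp(u)v$ is attainable. On the quadric we have
\[
uv=\exp(u)v-v-u\cdot\Big(\zeta^2-\frac{\eps^2}{4}\Big)\frac{\exp(u)-1-u}{u^2},
\]
so $uv$ is attainable. Now write $\zeta^2-uv=\zeta_1^2+\zeta_2^2+\zeta_3^2$ with $\zeta_3=\zeta$. Then $\zeta_1^2+\zeta_2^2=-uv$ is attainable, hence so are its two cyclic permutations. The sum of the three is the non-zero constant $\eps^2/2$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We return to the variety \eqref{eqY}, with its function $\rho$, its Lagrangian $P$, and its Hamiltonian flow $\phi_\theta$. The conjugation $\sigma$ preserves $\rho$ and commutes with $\phi_\theta$. We will make the isotopy $\phi_\theta|_P$ stationary over a ball, remove that ball, and glue copies of what remains onto $T^*L$.

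\emph{Step 1: an invariant plane.} Let $D\subset Y$ be the set of real points with $S$ positive definite and $x>0$. On $D$ we have $\det S\geq1$ and $xy\geq1$, so $D$ is open and closed in the fixed locus of $\sigma$. Writing $S=\sqrt{1+\eps x}\,S_1$, we see that $D\cong\RR^n$ is parametrised by $x>0$, real $\xi$ and $z$, and positive definite $S_1$ of determinant $1$. In particular $D$ is preserved by $\phi_\theta$ and by the Liouville flow. When $\eps=0$ it meets $P$ only at $(S,\xi,z,x,y)=(I,0,0,1,1)$, where $TD=iTP$. Applying $\Phi^{-1}$, we see that for small $\eps$ it still meets $P$ transversely in a single point $o$.

We claim that $o$ can be made the only critical point of $\rho|_D$. At a point of $D$ with $(\xi,z)\neq0$, scaling up $(\xi,z)$ with $S$ and $x$ fixed increases both $\rho_0$ and $\kappa$ to first order. At a point with $(\xi,z)=0$ and $S_1\neq I$, increasing $\tr S_1$ with $x$ fixed does the same, because $\|S\|^2=(\tr S)^2-2\det S$. The remaining points form a curve parametrised by $x>0$, on which
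\[
y=x^{-1}+2\eps\sqrt{x^{-2}+\eps x^{-1}},\qquad\rho_0=2+2\eps x+x^2+y^2,\qquad\kappa=2+2\eps x+\eps^{-4}y^2.
\]
The square root is the norm of a pair of positive convex functions, so $y$ is positive and strictly convex. Hence $\rho_0$ and $\kappa$ are strictly convex and proper on this curve. Each therefore has a single critical point on $D$, and a non-trivial, non-negative combination of their differentials can vanish on $TD$ only along the compact arc joining these two points. The critical point of $\rho_0|_D$ has value less than $6$, as we see by setting $x=1$.

When applying Lemma \ref{lemMoser}, we prescribe a compact set containing neighbourhoods of this arc and of $\{\rho_0\leq6\}$. Then $\rho|_D$ has no critical points with $\rho_0\geq6$. On $\{\rho_0\leq6\}$ it is a $C^2$-small perturbation of the function $\rho_0|_D$ for $\eps=0$. By the argument just given, that function has a single critical point, which is non-degenerate because $D$ is transverse to $P$. The claim follows for small $\eps$. Consequently, every Liouville trajectory in $D\setminus\{o\}$ tends to $o$ in backward time and to infinity in forward time.

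\emph{Step 2: the skeleton.} The critical points of $\rho$ outside $P$ form a compact set disjoint from $P\cup D$. Perturb $\rho$ near this set to make it Morse there, and pull back the new Liouville form by the Moser diffeomorphism. We obtain a Liouville form $\lambda$ for the original symplectic form, unchanged near $P\cup D$ and near infinity. Let $Z$ be its Liouville field. The \emph{skeleton}, meaning the compact set of points with bounded forward trajectory, is now the union of $P$ and finitely many stable manifolds. These are isotropic \cite{CE}, so they have dimension at most $n$. Extending the radial coordinate of the conical end by the flow gives a proper continuous function $H_Y:Y\to[0,\infty)$. It vanishes exactly on the skeleton, and elsewhere it is smooth with $ZH_Y=H_Y$.

A Liouville form which vanishes at every point of a Lagrangian is isomorphic, near that Lagrangian, to the canonical form on its cotangent bundle \cite[Chapter V]{GS}. Extending this isomorphism by the flow identifies $T^*P$, with its canonical form, with the open set of points of $Y$ which tend to $P$ in backward time. By Step 1 we have $D\subset T_o^*P$, and equality holds because $D$ is closed and $n$-dimensional.

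Let $K$ be the subset of the cosphere bundle $S^*P$ formed by the rays that lie in the skeleton. It is compact, is a finite union of submanifolds of dimension at most $n-1$, and is disjoint from $S_o^*P$. We will use the following observation repeatedly.
\begin{itemize}
\item[$(*)$] If a sequence of covectors in $T^*P$ converges to a point of $Y\setminus T^*P$, then their lengths tend to infinity and their directions approach $K$.
\end{itemize}
The first assertion holds because disc bundles are compact. For the second, note that $H_Y$ is bounded on the sequence, while $H_Y(p)/|p|$ is a continuous function on $S^*P$ with zero set $K$.

\emph{Step 3: fixing a ball.} Choose a closed ball $B\subset P$ around $o$ over which $K$ has no points. By $(*)$, the set $T^*B$ is closed in $Y$. For $\theta\in[0,\pi]$ the Lagrangian $\phi_\theta(P)$ meets $D=T_o^*P$ transversely in one point, since $\phi_\theta$ preserves $D$. By compactness, after shrinking $B$ each intersection $\phi_\theta(P)\cap T^*B$ is the graph of $\rmd k_\theta$, for a smooth family of functions $k_\theta$ on $B$ with $k_0=k_\pi=0$.

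Let $\chi$ be a cutoff function supported in the interior of $B$ and equal to $1$ near a smaller ball $B'$. Fibrewise translation by $-\rmd(\chi k_\theta)$ extends by the identity to a symplectomorphism of $Y$. Composing $\phi_\theta|_P$ with it gives Lagrangian embeddings $f_\theta:P\to Y$ with $f_\theta(P)\cap T^*B'=B'$. Now precompose with an isotopy of $P$ extending the isotopy of balls $f_\theta^{-1}|_{B'}$. After this, every $f_\theta$ is the inclusion on $B'$, the map $f_0$ is the inclusion of $P$, and $f_\pi$ is a diffeomorphism $g'$ of $P$ isotopic to $g$.

Take a closed ball $B''$ in the interior of $B'$, and put $P^\circ=P\setminus B''$ and $Y^\circ=Y\setminus T^*B''$. Then $f_\theta$ restricts to a compactly supported Lagrangian isotopy of $P^\circ$ in $Y^\circ$.

\emph{Step 4: gluing.} A regular neighbourhood of an odd pair is the plumbing of $S^{n-2}\times D^2$ with the non-trivial $D^{n-2}$-bundle over $S^2$. The closure of $P^\circ$ is this same plumbing, around a fibre and a section of $P$. So each $(A_i,F_i)$ gives an embedding $e_i$ of this closure into $L$, and hence a copy $K_i\subset S^*L$ of $K$. Lifts of vector fields on $L$ span the tangent spaces of $S^*L$, and $2(n-1)<\dim S^*L$. By transversality, a small isotopy of the $e_i$ therefore makes the $K_i$ pairwise disjoint.

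Form $X$ from $T^*L$ by gluing on a copy $Y_i^\circ$ of $Y^\circ$ for each $i$, along the open embedding $T^*P^\circ\to T^*L$ induced by $e_i$. By $(*)$, a sequence in $T^*L$ which converges to a point of $Y_i^\circ\setminus T^*L$ has no limit in $T^*L$, nor in $Y_j^\circ\setminus T^*L$ for $j\neq i$. Thus $X$ is Hausdorff. The Liouville forms glue to a form on $X$ which vanishes on $L$. Its flow is complete, because this is true on each piece.

To see that $X$ is a Liouville manifold, choose smooth functions $\chi_i:S^*L\to[0,1]$ which equal $1$ near $K_i$ and have disjoint supports lying over $e_i(P^\circ)$. Write $H_i$ for the copy of $H_Y$ on $Y_i^\circ$, and on $T^*L$ define
\[
H=\Big(1-\sum_i\chi_i\Big)|p|+\sum_i\chi_iH_i.
\]
By $(*)$, this agrees with $H_i$ near $Y_i^\circ\setminus T^*L$, so it extends continuously to $X$. Where it is positive, $H$ is smooth and satisfies $ZH=H$. A point with $H\leq1$ either has $|p|\leq2$, or for some $i$ has $H_i\leq2$ and lies in the union of $Y_i^\circ\setminus T^*L$ with the closed cone over $\operatorname{supp}\chi_i$. This union is closed as a subset of $Y$, so $\{H\leq1\}$ is compact. It is therefore a Liouville domain, and its completion is $X$.

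For each $i$, move $e_i(P^\circ)$ by $f_\theta$ inside $Y_i^\circ$ and keep the rest of $L$ fixed. Since $L\cap Y_i^\circ=e_i(P^\circ)$, this is an isotopy of Lagrangian embeddings of $L$ in $X$. They are exact because $\rH^1_c(P^\circ;\RR)=0$. The Hamiltonian extension ends at an element of $\Ham(X,L)$ which is $g'$ on $e_i(P^\circ)$ and the identity on the rest of $L$. In the splitting
\[
\rH_2(L;\ZZ)=\ZZ[A_i]\oplus\rH_2(L\setminus e_i(P^\circ);\ZZ)
\]
it negates the first summand and fixes the second. The second summand pairs trivially with $F_i$, so this is the required reflection.
\end{proof}

\begin{proof}[Proof of the corollary]
(a) One direction is Theorem \ref{thmA}(a). For the other, let $n\geq4$ and take $P_4\times T^{n-4}\subset Y\times T^*T^{n-4}$, with the product of the diffeomorphism from Theorem \ref{thmB} and the identity. For $2\leq j\leq n-2$, this acts as $-1$ on the non-zero free summand $\rH_2(P_4)\otimes\rH_{j-2}(T^{n-4})$ of $\rH_j$.

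(b) The homology of $L$ is free and lies in degrees $0$, $2$, $n-2$ and $n$. For any relatively exact embedding, $\HLM{\ZZ}$ fixes $[L]$, so by Poincar\'e duality it acts faithfully on $\rH_2(L;\ZZ)=\ZZ^k$. It acts trivially modulo $2$ by \cite{HLL}. This gives the upper bound.

Let $A_i$ and $F_i$ be a section and a fibre in the $i$th summand. For $j\neq i$, form a sphere $F_{ij}$ in the class $[F_i]+[F_j]$ by tubing $F_i$ to $F_j$ away from $A_i$. Apply Theorem \ref{thmC} to all of the odd pairs $(A_i,F_i)$ and $(A_i,F_{ij})$. The first reflection negates the basis vector $[A_i]$ and fixes the others. Its product with the second is an elementary matrix $[A_j]\mapsto[A_j]\pm2[A_i]$. By the Euclidean algorithm, these sign changes and elementary matrices generate the level-$2$ congruence subgroup.

(c) If the universal cover of $Q$ is spin then so is that of $L$, and Theorem \ref{thmA}(b) applies. Otherwise $Q$ contains a $2$-sphere on which $w_2$ is non-zero, and we may take it to be embedded since $n\geq5$. Tubing it to $S^2\times\mathrm{pt}$ gives a sphere $A$ which forms an odd pair with $F=\mathrm{pt}\times S^{n-2}$. Theorem \ref{thmC} gives a monodromy negating $[A]$, and $[A]$ has infinite order because $A\cdot F=1$.
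\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic automorphisms of $\CC^n$}, Invent. Math., 110 (1992), pp.~371--388.

\bibitem{CE}
K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Colloquium Publications 59, Amer. Math. Soc., 2012.

\bibitem{CP}
S.~Courte and N.~Porcelli, \emph{On the parametrised Whitehead torsion of families of nearby Lagrangian submanifolds}, arXiv:2506.06110.

\bibitem{Georgieva}
P.~Georgieva, \emph{The orientability problem in open Gromov--Witten theory}, Geom. Topol., 17 (2013), pp.~2485--2512.

\bibitem{GS}
V.~Guillemin and S.~Sternberg, \emph{Geometric asymptotics}, Mathematical Surveys 14, Amer. Math. Soc., 1977.

\bibitem{Hofer}
H.~Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 5 (1988), pp.~465--499.

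\bibitem{HLL}
S.~Hu, F.~Lalonde, and R.~Leclercq, \emph{Homological Lagrangian monodromy}, Geom. Topol., 15 (2011), pp.~1617--1650.

\bibitem{Lazarev}
O.~Lazarev, \emph{Maximal contact and symplectic structures}, arXiv:1810.11728.

\bibitem{Porcelli}
N.~Porcelli, \emph{Families of relatively exact Lagrangians, free loop spaces and generalised homology}, arXiv:2202.09677.

\bibitem{PorcelliC0}
N.~Porcelli, \emph{$C^0$ Lagrangian monodromy}, arXiv:2404.04591.

\bibitem{PS}
N.~Porcelli and I.~Smith, \emph{Bordism from quasi-isomorphism}, arXiv:2509.21587.

\bibitem{Seidel}
P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, Zurich Lectures in Advanced Mathematics, Eur. Math. Soc., 2008.

\bibitem{Smith}
J.~Smith, \emph{Hamiltonian isotopies of relatively exact Lagrangians are orientation-preserving}, arXiv preprint, January 2024.

\bibitem{Yau}
M.-L.~Yau, \emph{Monodromy and isotopy of monotone Lagrangian tori}, arXiv:0807.3404.

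\end{thebibliography}

\end{document}
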